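\documentclass[11pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definitionalph}{Definition}
\renewcommand{\thedefinitionalph}{\Alph{definitionalph}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\cC}{\mathcal{C}}
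\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hit}{Hit}

\title{Regularized $L^2$-metrics on moduli spaces of framed wild harmonic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tulli realized the Ooguri-Vafa space as a set of framed wild harmonic bundles, and Nackan showed that its holomorphic symplectic forms are regularized Atiyah-Bott forms. We show that this is the first case of a general construction. On any curve, in any rank, and for unramified poles of any order, framed harmonic bundles with varying parabolic weights and residues form a smooth manifold with a regularized $L^2$-metric. This metric is pseudo-hyperk\"ahler wherever it is nondegenerate, and the usual Hitchin moduli spaces are its quotients by a torus. For tame and generic irregular poles, we prove that a large cutoff makes it positive definite over any bounded part of the Hitchin base. In the parabolic case such metrics were conjectured to exist by Dimakis, Fredrickson and Yae. Finally, we compute the metric in Tulli's example from Hitchin's equations, and obtain the Ooguri-Vafa metric on the whole space.
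\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hitchin's $L^2$-metric \cite{Hit87} makes sense for harmonic bundles with poles as long as the singular behaviour is held fixed \cite{Kon93,Nak96,BB04}. The parabolic weights and the residues are then parameters. They come in triples, like the values of a hyperk\"ahler moment map. One therefore hopes for a larger hyperk\"ahler manifold on which they vary, and of which the usual moduli spaces are quotients. The obstacle is that a variation of these parameters has infinite $L^2$-norm.

This problem has arisen from two directions.
\begin{itemize}
\item The Ooguri-Vafa space \cite{OV96,GW00} is the local model in the picture of Hitchin's metric due to Gaiotto, Moore and Neitzke \cite{GMN10}. Tulli \cite{Tul25} gave a bijection between it and a \emph{set} of framed rank $2$ harmonic bundles on $\mathbb{CP}^1$ with varying weight and residue. Nackan \cite{Nac24} identified its twistor family of symplectic forms with a regularized Atiyah-Bott form, and its metric on the Hitchin section with a regularized $L^2$-metric. He left open the gauge-theoretic construction of the moduli space, the metric away from the Hitchin section, and the extension to several poles and higher rank.

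\item For parabolic Higgs bundles, framed moduli spaces with varying residues were constructed in \cite{CFW24}. Fredrickson, Mazzeo, Swoboda and Weiss \cite{FMSW26} pointed out that a hyperk\"ahler structure on a larger space, on which the weights also vary, would explain why the periods of Hitchin's metric are affine in the parameters. Dimakis, Fredrickson and Yae \cite{DFY26} constructed a space of determinant-framed parabolic bundles over the parameter space. They conjectured that the part of it lying over a compact set of parameters and a compact subset of the Hitchin base carries a hyperk\"ahler metric.
\end{itemize}

In this paper we construct the larger manifold and its metric, for every curve, every rank, and every collection of unramified irregular types. The metric is indefinite in general, but its signature is that of a finite-dimensional symmetric operator $V_\ell$, up to a positive summand. Estimating $V_\ell$ gives honest hyperk\"ahler metrics around entire Hitchin fibres. Computing it in Tulli's example gives the Ooguri-Vafa potential, without any use of Stokes data.

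\subsection{A schematic guide}

View each puncture as a cylindrical end with coordinate $t=-\log|z|$, and let $\z$ be the vector space in which the weights lie. Three kinds of asymptotic data play a role.
\begin{enumerate}
\item A \emph{deformation} $v$ of a harmonic bundle tends to a constant $v_\infty\in\z\otimes\HH$. The imaginary part of $v_\infty$ is the variation of the weights and residues. The real part is a term $b\,dt$ in the connection, and we need it because the complex structures mix all four parts.
\item An \emph{infinitesimal gauge transformation} may grow like $b(t-\ell)+c$, where $\ell\in\R$ is a cutoff. The term $b(t-\ell)$ produces $b\,dt$, and we divide by it. The term $c$ rotates the framing, and we do not divide by it.
\item A \emph{harmonic} infinitesimal gauge transformation has $c=V_\ell b$ for a symmetric operator $V_\ell=V_0+\ell$. We call $V_\ell$ the \emph{Robin operator}, by analogy with the Robin constant of a Green's function.
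\end{enumerate}
At an irreducible solution where $V_\ell$ is invertible, the tangent space and the metric turn out to be
\begin{equation}\label{eq:intro-split}
\{L^2\text{ harmonic deformations}\}\oplus(\z\otimes\HH),\qquad g_{L^2}\oplus 2\pi V_\ell .
\end{equation}

\subsection{Detailed summary and strategy}

\subsubsection{The regularized metric}

Fix a compact connected Riemann surface $C$ and a finite set $D\neq\emptyset$. At each $p\in D$ fix a block decomposition of $\C^n$ and an irregular type $Q_p$ that is scalar on each block. We allow $Q_p=0$, in which case $p$ is a tame pole with a flag of arbitrary type. The weights and residues are scalar on each block, and form a vector $x=(x_1,x_2,x_3)\in\z\otimes\R^3$. We exclude only the \emph{resonant} values of $x$, at which two blocks have the same irregular type, residue, and weight modulo $\Z$.

Let $\X$ be the moduli space of $\SU(n)$ harmonic bundles with these singularities, framed by trivializing the determinant of each block at infinity (Definition~\ref{def:moduli}). It contains all irreducible solutions, and if some pole has a full flag it contains all solutions. A torus $T$ with Lie algebra $\z$ acts by changing the framing.

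\begin{definitionalph}\label{def:A}
Let $C_R$ be the surface cut off at $t=R$. For deformations $v,v'$ and $\ell\in\R$, put
\begin{equation}\label{eq:pairing}
\ip{v,v'}_\ell=\lim_{R\to\infty}\left[\int_{C_R}\ip{v,v'}-2\pi(R-\ell)\ip{v_\infty,v'_\infty}\right],
\end{equation}
and $\omega^\ell_q(v,v')=\ip{qv,v'}_\ell$ for $q=I,J,K$.
\end{definitionalph}

\begin{theoremalph}\label{thm:A}
The space $\X$ is a smooth manifold, and $\omega_I^\ell,\omega_J^\ell,\omega_K^\ell$ are closed $2$-forms on it.
\begin{enumerate}[(i)]
\item The forms are nondegenerate exactly where $V_\ell$ is invertible. On this open set they define a pseudo-hyperk\"ahler structure, whose metric $g_\ell$ is the pairing \eqref{eq:pairing} of harmonic representatives.
\item The metric $g_\ell$ is positive definite exactly where $V_\ell>0$. The open sets $\{V_\ell>0\}$ increase with $\ell$ and exhaust $\X$.
\item The torus $T$ preserves the three forms and has moment map $2\pi x$. The hyperk\"ahler quotients of the irreducible locus are the moduli spaces with fixed weights and residues, with their usual $L^2$-metrics.
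\item The regularized Atiyah-Bott form of the flat connections $\zeta^{-1}\theta+d_A+\zeta\theta^\dagger$ is the twistor family
\[
\Omega^{\mathrm{reg}}_\zeta=-\tfrac{i}{2}\zeta^{-1}(\omega^\ell_J+i\omega^\ell_K)-\omega^\ell_I-\tfrac{i}{2}\zeta(\omega^\ell_J-i\omega^\ell_K).
\]
\end{enumerate}
\end{theoremalph}

For $\ell=0$ the form in (iv) is regularized exactly as in \cite{Nac24}. One consequence of the theorem is that the periods of the $L^2$-metrics are affine in the parameters, for poles of any order (Corollary~\ref{cor:periods}).

\subsubsection{Positivity}

Write $\Hit=(\tr\theta^2,\dots,\tr\theta^n)$ for the Hitchin map. It takes values in a finite-dimensional space of meromorphic differentials.

\begin{theoremalph}\label{thm:B}
Suppose that at each pole either $Q_p=0$, or the leading coefficient of $Q_p$ has $n$ distinct eigenvalues. Let $\mathcal P$ be a compact set of nonresonant parameters and let $\mathcal B$ be a bounded subset of the Hitchin base. Then for all sufficiently large $\ell$, the metric $g_\ell$ is positive definite, and hence hyperk\"ahler, on all of $x^{-1}(\mathcal P)\cap\Hit^{-1}(\mathcal B)\subset\X$.
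\end{theoremalph}

When all poles are tame, this is the statement conjectured in \cite{DFY26}, for our model of the space of determinant-framed bundles. (We do not carry out a comparison of the function spaces in the two constructions.) For irregular poles it gives analogues of the Ooguri-Vafa space in higher dimension and rank. The spectral curves over $\mathcal B$ may be arbitrarily singular.

\subsubsection{The Ooguri-Vafa space}

Now take $C=\mathbb{CP}^1$, $D=\{\infty\}$, $n=2$ and $Q=\frac12z^2H$, where $H=\diag(1,-1)$. This is the setting of \cite{Tul25,Nac24}. Here $\det\theta=-(z^2+2m)\,dz^2$. Identifying $\z=\R\, iH$ with $\R$, we have $x_2+ix_3=-2im$, and $x_1\in\R/\Z$ is the parabolic weight up to sign.

\begin{theoremalph}\label{thm:C}
In this case $\X$ is a connected $4$-manifold, $x$ identifies $\X/T$ with $\R/\Z\times\C$, and for $m\neq0$
\begin{equation}\label{eq:OVV}
V_\ell=\ell-\frac12\log\frac{|m|}{2}+\sum_{N\geq1}\cos(2\pi Nx_1)\,K_0(4\pi N|m|).
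\end{equation}
For some $\Lambda\in\C^*$ with $|\Lambda|=4e^{2\ell}$, the part of $(\X,g_\ell)$ over the base of the Ooguri-Vafa space $\mathcal M^\ov(\Lambda)$ is isomorphic to $(\mathcal M^\ov(\Lambda),4\pi^2g^\ov)$ as a hyperk\"ahler manifold.
\end{theoremalph}

We also answer a question from \cite{Nac24} about the magnetic angle $\theta_m$ and its semiflat counterpart $\theta_m^{\mathrm{shift}}$, which were shown there to agree on the Hitchin section.

\begin{theoremalph}\label{thm:D}
The equality $\theta_m=\theta_m^{\mathrm{shift}}$ holds wherever $m\neq0$.
\end{theoremalph}

\subsubsection{Related work and scope}

The device of subtracting the limit from the integrand, while admitting gauge transformations of linear growth, is due to Bielawski \cite{Bie98} for Nahm's equations on a half-line; see also \cite{DKR16}. Symplectic moduli spaces with varying boundary data go back to Jeffrey \cite{Jef94} and, for irregular connections, to Boalch \cite{Boa01}. Simpson \cite{Sim23} showed that framed tame harmonic bundles with varying parameters are governed by a mixed twistor structure of weights $0,1,2$. Heuristically, $V_\ell$ combines the weight $0$ and weight $2$ parts into the weight $1$ summand $\z\otimes\HH$ of \eqref{eq:intro-split}. Theorem~\ref{thm:D} rests on an observation of Mochizuki \cite{Moc24}.

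We do not treat ramified irregular types, or residues that fail to be scalar on a block. We also do not express $\Omega^{\mathrm{reg}}_\zeta$ in terms of Stokes data in general.

\subsection{Organization of the paper}

Section~\ref{sec:setup} fixes notation and defines $\X$. Section~\ref{sec:robin} introduces the Robin operator and describes harmonic deformations. Theorem~\ref{thm:A} is proved in Section~\ref{sec:moduli}, Theorem~\ref{thm:B} in Section~\ref{sec:positivity}, and Theorems~\ref{thm:C} and~\ref{thm:D} in Section~\ref{sec:OV}. The weighted elliptic estimates are collected in Appendix~\ref{sec:appendix}.

\section{Background and setup}\label{sec:setup}

\subsection{Hitchin's equations in quaternionic form}

We work on the trivial $\SU(n)$-bundle over $C\setminus D$, with $\ip{\xi,\eta}=-\tr\xi\eta$. Near each $p\in D$ fix a coordinate $z$ defined beyond the closed unit disc, with these discs disjoint. Write $z=e^{-w}$ and $w=t+iy$, so that the \emph{end} at $p$ is $\{t\geq0\}$. Choose a conformal metric equal to $|dw|^2$ on the ends. Let $\chi$ be a function of $t$ which is supported in the ends and equals $1$ for $t\geq1$.

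A \emph{configuration} $X$ is a unitary connection $A$ together with an $\mathfrak{sl}_n$-valued $(1,0)$-form $\theta$. In any holomorphic coordinate $w=t+iy$ we write
\[
A=X_0\,dt+X_1\,dy,\qquad \theta=f\,dw,\qquad f=\tfrac12(X_2+iX_3),\qquad X_\mu\in\su(n).
\]
Put $\nabla_0=\partial_t+\ad X_0$, $\nabla_1=\partial_y+\ad X_1$, $\nabla_2=\ad X_2$, $\nabla_3=\ad X_3$, and $\ad F_{\mu\nu}=[\nabla_\mu,\nabla_\nu]$. Hitchin's equations $F_A+[\theta,\theta^\dagger]=0$ and $\bar\partial_A\theta=0$ become
\begin{equation}\label{eq:hitchin}
F_{01}+F_{23}=F_{02}+F_{31}=F_{03}+F_{12}=0 .
\end{equation}
A deformation $v=(v_0,v_1,v_2,v_3)$ takes values in $\su(n)\otimes\HH$, and $I,J,K$ act by left multiplication. For example, $Iv=(-v_1,v_0,-v_3,v_2)$. These operators and the density $\ip{v,v'}\,dt\,dy$ do not depend on the coordinate.

The infinitesimal gauge action is $\nabla\xi=(\nabla_0\xi,\dots,\nabla_3\xi)$, and we set $\Delta=\nabla^*\nabla$. The linearization of \eqref{eq:hitchin} is
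\[
\sL v=(\nabla^*Iv,\ \nabla^*Jv,\ \nabla^*Kv),
\]
and we put $\cD v=(-\nabla^*v,\sL v)$. At a solution,
\begin{equation}\label{eq:quat}
\nabla^*I\nabla=\nabla^*J\nabla=\nabla^*K\nabla=0 .
\end{equation}
A section $\xi$ is \emph{parallel} if $\nabla\xi=0$. A solution is \emph{irreducible} if it has no nonzero parallel section.

Let $a,a'$ be the variations of $\zeta^{-1}\theta+d_A+\zeta\theta^\dagger$ induced by $v,v'$. Expanding gives the pointwise identity
\begin{equation}\label{eq:AB}
\tr(a\wedge a')=\Big[-\tfrac{i}{2\zeta}\big(\ip{Jv,v'}+i\ip{Kv,v'}\big)-\ip{Iv,v'}-\tfrac{i\zeta}{2}\big(\ip{Jv,v'}-i\ip{Kv,v'}\big)\Big]dt\wedge dy .
\end{equation}

\subsection{Boundary conditions}

At $p\in D$ fix a decomposition $\C^n=\bigoplus_j\C^{n_j}$. Let $L_p\subset\SU(n)$ be the block diagonal subgroup and let $S_p=\prod_j\SU(n_j)$. Their Lie algebras satisfy $\lf_p=\z_p\oplus\s_p$, where $\z_p$ consists of the elements that are scalar on each block. Fix $Q_p\in z^{-1}\z_p^\C[z^{-1}]$. We drop the subscript $p$ to denote the product over $D$, and put $T=L/S$.

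For $x\in\z\otimes\R^3$, the \emph{model solution} $X^\md(x)$ on the ends is
\[
X_0=0,\qquad X_1=x_1,\qquad X_2+iX_3=2\partial_wQ+x_2+ix_3 .
\]
Thus $x_1$ gives the parabolic weights, and the residue of $\theta$ is $-\frac12(x_2+ix_3)$.

On the $(j,l)$ block of a matrix, $\ad x$ is multiplication by $ix^{jl}$ for some $x^{jl}\in\R^3$. Let $\kappa_{jl}\geq0$ be the pole order of the difference of the $j$th and $l$th entries of $Q_p$. Define $\gap(x)$ to be the minimum of $1$ and the distances from $x^{jl}$ to $\Z\times\{0\}\times\{0\}$, taken over all poles and all $j\neq l$ with $\kappa_{jl}=0$. The parameter $x$ is \emph{nonresonant} if $\gap(x)>0$.

\subsection{The framed moduli space}

On the ends, let $\rho$ act on the $(j,l)$ block as multiplication by $e^{\kappa_{jl}t}$. Let $W^k_\gamma$ consist of the locally $W^{k,2}$ sections with $e^{\gamma t}\rho^{a}\partial^\beta\eta\in L^2$ whenever $a+|\beta|\leq k$. Elements of $W^2_\gamma$ are $O(e^{-\gamma t})$. Since $\kappa_{jl}\leq\max(\kappa_{jh},\kappa_{hl})$, the usual multiplication rules hold:
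\begin{equation}\label{eq:mult}
W^k_\gamma\cdot W^{k'}_{\gamma'}\subset W^{k'}_{\gamma+\gamma'}\quad(k\geq2,\ k\geq k'),\qquad W^1_\gamma\cdot W^1_{\gamma'}\subset W^0_{\gamma+\gamma'} .
\end{equation}

For $\delta>0$, let $\cC_\delta$ be the set of locally $W^{2,2}$ configurations which on the ends have the form $X^\md(x)+u$, with $\gap(x)>\delta$ and $u\in W^2_\delta$. It is an open subset of an affine Hilbert space. Let $\cG_\delta$ be the Hilbert Lie group of gauge transformations $g$ with $g-\chi s\in W^3_\delta$ for some $s\in S$. By \eqref{eq:mult}, it acts smoothly on $\cC_\delta$, and \eqref{eq:hitchin} defines a smooth map $\cC_\delta\to(W^1_\delta)^3$.

Gauge transformations with limit in $L$ induce the action of $T$. We fix signs so that $c\in\z$ generates $\nabla(\chi c)$. The lattice $\Gamma=\{\lambda\in\z:e^{2\pi\lambda}=1\}$ acts by \emph{Hecke modifications}. These are gauge transformations equal to $e^{\lambda y}$ on the ends, and they translate $x_1$ by $-\lambda$.

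\begin{definition}[Framed moduli space]\label{def:moduli}
Let $\widetilde\X_\delta$ be the set of solutions in $\cC_\delta$ whose stabilizer in $\cG_\delta$ consists of multiples of the identity, modulo $\cG_\delta$. Put $\widetilde\X=\bigcup_{\delta>0}\widetilde\X_\delta$ and $\X=\widetilde\X/\Gamma$.
\end{definition}

The union is justified in Section~\ref{sub:manifold}. A stabilizing gauge transformation is parallel, so it is determined by its limit at one pole. Hence the condition on stabilizers holds for irreducible solutions, and for all solutions if some $S_p$ is trivial. It implies:
\begin{equation}\label{eq:star}
\text{no nonzero parallel section has its limit in }\s .
\end{equation}

\section{The Robin operator}\label{sec:robin}

Fix a solution $X\in\cC_\delta$ satisfying \eqref{eq:star}, and fix $0<\eps<\delta$. The smaller weight leaves room for factors of $t$. Define
\[
\cE=\{\chi(bt+c)+W^3_\eps:\ b,c\in\lf\},\qquad \cV=\{\chi v_\infty+W^2_\eps:\ v_\infty\in\z\otimes\HH\}.
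\]
For $\xi\in\cE$ we write $b(\xi)$ and $c(\xi)$ for the coefficients, and put $c_\ell=c+\ell b$, so that $\xi\sim b(t-\ell)+c_\ell$.

\subsection{Harmonic sections}

\begin{prop}[Fredholm theory]\label{prop:fredholm}
The kernel $\cN$ of $\Delta$ in $W^0_{-\delta}$ is a finite-dimensional subspace of $\cE$. For $0<\gamma\leq\delta$, the map $\Delta:W^3_\gamma\to W^1_\gamma$ is injective, and its image is the $L^2$-annihilator of $\cN$. The kernel of $\cD$ on $\cV$ is finite-dimensional.
\end{prop}
\begin{proof} See Appendix~\ref{sec:appendix}. \end{proof}

For $\xi,\eta\in\cE$, integration by parts gives
\begin{equation}\label{eq:green1}
\int\ip{\Delta\xi,\eta}-\ip{\xi,\Delta\eta}=2\pi\big(\ip{c(\xi),b(\eta)}-\ip{b(\xi),c(\eta)}\big).
\end{equation}
The right side is a symplectic form on $\lf\oplus\lf$.

\begin{lemma}[Boundary values]\label{lem:lagrangian}
\begin{enumerate}[(i)]
\item An element of $\cN$ with $b=0$ is parallel.
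\item The map $(b,c):\cN\to\lf\oplus\lf$ is injective, and its image $\mathcal L$ is Lagrangian.
\item If $\mathcal L'$ is a Lagrangian subspace with $\mathcal L'\cap\mathcal L=0$, then $\Delta$ maps $\{\xi\in\cE:(b,c)\in\mathcal L'\}$ isomorphically onto $W^1_\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $b=0$ there is no boundary term in $0=\int\ip{\Delta\xi,\xi}=\int|\nabla\xi|^2$. This gives (i), and also injectivity, because parallel sections have constant length. A pair $(b,c)$ lies in $\mathcal L$ if and only if $\Delta(\chi(bt+c))\in\Delta W^3_\eps$. By Proposition~\ref{prop:fredholm} and \eqref{eq:green1}, this says that $(b,c)$ is symplectically orthogonal to $\mathcal L$. So $\mathcal L$ is Lagrangian.

In (iii) the pairing \eqref{eq:green1} between $\mathcal L'$ and $\mathcal L$ is perfect. Given $h\in W^1_\eps$, there is therefore a unique $(b,c)\in\mathcal L'$ for which $h-\Delta(\chi(bt+c))$ annihilates $\cN$. Now apply Proposition~\ref{prop:fredholm}.
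\end{proof}

Let $\cK=\{\xi\in\cN:b(\xi)\in\z\}$ and $\w=b(\cK)$. Since $\mathcal L$ is Lagrangian, $b(\cN)$ is the orthogonal complement in $\lf$ of the limits of parallel sections. Hence $\w$ is the orthogonal complement in $\z$ of the $\z$-components of these limits. In particular $\w=\z$ if $X$ is irreducible.

\begin{definition}[Robin operator]
For $b\in\w$ choose $\xi\in\cK$ with $b(\xi)=b$, and let $V_\ell b$ be the orthogonal projection of $c_\ell(\xi)$ to $\w$.
\end{definition}

The choice of $\xi$ is unique up to a parallel section, so $V_\ell$ is well defined. It is symmetric by \eqref{eq:green1}, and $V_\ell=V_0+\ell$. The gauge transformations that we divide by are
\[
\cE_\ell=\{\xi\in\cE:\ b(\xi)\in\z,\ c_\ell(\xi)\in\s\}.
\]

\begin{lemma}[Degeneracy criterion]\label{lem:criterion}
If $V_\ell$ is invertible, then $\Delta:\cE_\ell\to W^1_\eps$ is an isomorphism. Otherwise $\cE_\ell$ contains a harmonic section with $b\neq0$.
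\end{lemma}
\begin{proof}
The conditions defining $\cE_\ell$ are Lagrangian. A nonzero $\xi\in\cN\cap\cE_\ell$ has $b\neq0$ by \eqref{eq:star}, and $V_\ell b=0$. So the first claim follows from Lemma~\ref{lem:lagrangian}. Conversely, suppose $\xi\in\cK$ has $b\neq0$ and $V_\ell b=0$. The $\z$-component of $c_\ell(\xi)$ is then orthogonal to $\w$, so it can be removed by subtracting a parallel section.
\end{proof}

\subsection{Harmonic deformations}

The pairing \eqref{eq:pairing} converges on $\cV$ and is invariant under $I,J,K$. If $\xi\in\cE$ has $b(\xi)\in\z$, then $\nabla\xi$ lies in $\cV$ and has limit $(b,0,0,0)$.

\begin{lemma}[Regularized Green's formula]\label{lem:green}
For such $\xi$ and all $v\in\cV$,
\[
\ip{\nabla\xi,v}_\ell=\int\ip{\xi,\nabla^*v}+2\pi\ip{c_\ell(\xi),v_{\infty,0}} .
\]
\end{lemma}
\begin{proof}
The boundary term on $C_R$ is $2\pi\ip{bR+c,v_{\infty,0}}+o(1)$. The regularization subtracts $2\pi(R-\ell)\ip{b,v_{\infty,0}}$.
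\end{proof}

Let $\cH$ be the kernel of $\cD$ on $\cV$, and let $\cH_0\subset\cH$ be the subspace on which $v_\infty=0$. Both are invariant under $I,J,K$, and neither depends on $\ell$.

\begin{prop}[Splitting]\label{prop:split}
We have $\cH=\cH_0\oplus\HH\cdot\nabla\cK$, and $v\mapsto v_\infty$ maps the second summand isomorphically onto $\w\otimes\HH$. The two summands are orthogonal for $\ip{\cdot,\cdot}_\ell$. This pairing is the $L^2$ inner product on the first, and is $2\pi\ip{V_\ell v_\infty,v'_\infty}$ on the second.
\end{prop}
\begin{proof}
By \eqref{eq:quat}, $\nabla\cK\subset\cH$. For $\xi\in\cK$, $v\in\cH$ and a unit quaternion $q$, Lemma~\ref{lem:green} gives
\[
\ip{q\nabla\xi,v}_\ell=2\pi\ip{c_\ell(\xi),(\bar qv_\infty)_0}.
\]
Taking $\xi$ parallel shows that $v_\infty\in\w\otimes\HH$ for every $v\in\cH$. By Lemma~\ref{lem:lagrangian}(i), $\nabla\xi$ is determined by $b(\xi)$. This gives the decomposition, and the displayed formula gives the pairing.
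\end{proof}

\section{The moduli space and its regularized forms}\label{sec:moduli}

\subsection{Smooth structure}\label{sub:manifold}

\begin{lemma}[Gauge transformations]\label{lem:gauge}
Suppose $X,X'\in\cC_\delta$ have the same parameter $x$ and are related by a unitary gauge transformation $g$ of $C\setminus D$. Then $g-\chi s\in W^3_\delta$ for some $s\in L$. Moreover, $\cG_\delta$ acts properly on $\cC_\delta$.
\end{lemma}
\begin{proof}
On the ends, $\nabla^\md g=gu-u'g$. Since $g$ is bounded, the right side lies in $W^0_\delta$. Lemma~\ref{lem:model} gives $g-\chi s\in W^1_\delta$ with $s$ block diagonal, and so $s\in L$. Substituting back twice and using \eqref{eq:mult} gives $g-\chi s\in W^3_\delta$.

Suppose now that $X_k$ and $X_k'=g_kX_k$ both converge. The same argument bounds $g_k-\chi s_k$ in $W^3_\delta$, so a subsequence converges weakly, with $s_k$ convergent. Multiplication by an element of $W^2_\delta$ is compact from $W^3_\delta$ to $W^2_\delta$. Hence $g_ku_k-u_k'g_k$ converges strongly, and the estimate in Lemma~\ref{lem:model}(a) shows that $g_k$ does too.
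\end{proof}

The tangent space of $\cC_\delta$ is $\{\chi(0,\dot x_1,\dot x_2,\dot x_3)+W^2_\delta\}$.

\begin{lemma}[Transversality]\label{lem:onto}
At a solution satisfying \eqref{eq:star}, the map $\sL:T\cC_\delta\to(W^1_\delta)^3$ is surjective.
\end{lemma}
\begin{proof}
By \eqref{eq:quat}, $\sL(I\nabla\eta_I+J\nabla\eta_J+K\nabla\eta_K)=-(\Delta\eta_I,\Delta\eta_J,\Delta\eta_K)$. By Proposition~\ref{prop:fredholm}, the image of $\sL$ is therefore the annihilator of a subspace of $\cN^3$. Let $(\eta_q)$ lie in this subspace. Testing against compactly supported $v$ gives $\sum_q q\nabla\eta_q=0$. The limit of this identity at infinity is $b(\eta_q)=0$ for each $q$, so each $\eta_q$ is parallel. Testing against $\chi(0,\dot x)$ now gives $c(\eta_q)\perp\z$. By \eqref{eq:star}, $\eta_q=0$.
\end{proof}

The solutions thus form a Hilbert submanifold near such a point. The map $\nabla:\Lie\cG_\delta\to T\cC_\delta$ is injective by \eqref{eq:star} and has closed image by Lemma~\ref{lem:model}. The slice theorem for proper actions makes $\widetilde\X_\delta$ a Hausdorff manifold, with tangent space
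\[
T_\delta=\ker(\sL|_{T\cC_\delta})\big/\nabla\Lie\cG_\delta .
\]

\begin{lemma}[Independence of the weight]\label{lem:weight}
For $0<\eps<\delta$, the map $T_\delta\to T_\eps$ is an isomorphism.
\end{lemma}
\begin{proof}
If $\xi\in\Lie\cG_\eps$ and $\nabla\xi\in W^2_\delta$, then $\nabla^\md\xi\in W^2_\delta$, and so $\xi\in\Lie\cG_\delta$ by Lemma~\ref{lem:model}. This proves injectivity.

Let $v\in T\cC_\eps$ satisfy $\sL v=0$. The image $\Delta W^3_\eps$ is closed and has finite codimension, so it has a complement spanned by smooth compactly supported sections. After subtracting $\nabla\xi$ with $\xi\in W^3_\eps$, we may therefore assume that $\cD v$ is smooth and compactly supported. Then $\cD^\md v\in W^1_\delta$ on the ends, and Lemma~\ref{lem:model} gives $v\in T\cC_\delta$.
\end{proof}

By Lemmas~\ref{lem:gauge} and~\ref{lem:weight}, the map $\widetilde\X_\delta\to\widetilde\X_\eps$ is an open embedding. So $\widetilde\X$ is a manifold. The lattice $\Gamma$ acts freely and properly discontinuously, since it translates $x_1$. Hence $\X$ is a manifold as well.

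\subsection{Completing the proof of Theorem~\ref{thm:A}}

Each $\omega_q^\ell$ is a bounded $2$-form with constant coefficients on $\cC_\delta$, and so is closed. It is invariant under $\cG_\delta$, $T$ and $\Gamma$. If $v\in\cV$ satisfies $\sL v=0$ and $\xi\in\cE$ has $b(\xi)\in\z$, then Lemma~\ref{lem:green} gives
\begin{equation}\label{eq:contract}
\omega^\ell_q(\nabla\xi,v)=-\ip{\nabla\xi,qv}_\ell=2\pi\ip{c_\ell(\xi),\dot x_q}.
\end{equation}
Here $\dot x_I,\dot x_J,\dot x_K$ denote the three imaginary components of $v_\infty$. The right side vanishes for $\xi\in\cE_\ell$, because $\s\perp\z$. In particular the forms descend to closed forms on $\X$.

Adding $\nabla(\chi b(t-\ell))$ changes the real part of $v_\infty$ by $b$. Together with Lemma~\ref{lem:weight}, this identifies the tangent space with
\begin{equation}\label{eq:tangent}
T_{[X]}\X=\ker(\sL|_\cV)\big/\nabla\cE_\ell .
\end{equation}
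By \eqref{eq:contract}, the forms can be evaluated on any representatives in \eqref{eq:tangent}.

\emph{Proof of (i).} If $V_\ell$ is invertible, Lemma~\ref{lem:criterion} says that each class in \eqref{eq:tangent} has a unique representative with $\nabla^*v=0$. So $T_{[X]}\X=\cH$. This is a finite-dimensional quaternionic vector space, and $g_\ell=\ip{\cdot,\cdot}_\ell$ is nondegenerate on it by Proposition~\ref{prop:split}. Hence the three forms are nondegenerate. Since some $V_\ell$ is invertible at each point, we also see that $\X$ is finite-dimensional.

If $V_\ell$ is not invertible, take a harmonic $\xi\in\cE_\ell$ with $b\neq0$. The vector $I\nabla\xi$ is nonzero in \eqref{eq:tangent}, since it has $\dot x_1=b$. But $\omega_J^\ell(I\nabla\xi,\cdot)=-\omega^\ell_K(\nabla\xi,\cdot)=0$. So $\omega_J^\ell$ is degenerate, and by cyclic symmetry so are the other two forms.

The locus where $V_\ell$ is invertible is therefore open. On it $I,J,K$ and $g_\ell$ are smooth, because they are determined algebraically by the forms; for instance $\omega_J^\ell(I\cdot,\cdot)=-\omega^\ell_K$. The form $\omega_J^\ell+i\omega_K^\ell$ is closed, nondegenerate and of type $(2,0)$ for $I$, so $I$ is integrable. Since $\omega_I^\ell$ is closed, $I$ is parallel. The same holds for $J$ and $K$. This is Hitchin's argument \cite{Hit87}, and it does not use positivity.

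\emph{Proof of (ii).} The criterion follows from Proposition~\ref{prop:split}. The signature of $g_\ell$ is locally constant, so $\{V_\ell>0\}$ is open. The rest follows from $V_\ell=V_0+\ell$.

\emph{Proof of (iii).} Taking $\xi=\chi c$ in \eqref{eq:contract} shows that $2\pi x$ is a moment map. The restriction of $\omega_q^\ell$ to a level set of $x$ does not depend on $\ell$, so we may assume that $V_\ell$ is invertible at the point considered. At an irreducible point $\w=\z$, so $dx$ is surjective, and its kernel is $\cH_0\oplus\nabla\cK$. For $\xi\in\cK$, the vector $\nabla\xi$ represents the action of $V_\ell b(\xi)\in\z$. So $\nabla\cK$ is the tangent space to the $T$-orbit. The quotient has tangent space $\cH_0$ with its $L^2$ inner product, which is the definition of Hitchin's metric with fixed parameters.

\emph{Proof of (iv).} Integrate \eqref{eq:AB} over $C_R$ and regularize as in \eqref{eq:pairing}. \qed

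\begin{cor}[Linearity of periods]\label{cor:periods}
Let $Z_x$ be a smooth family of closed oriented surfaces in the irreducible quotients, for $x$ in a connected open set of parameters. Then the periods of $\omega_I,\omega_J,\omega_K$ over $Z_x$ are affine functions of $x_1,x_2,x_3$ respectively. All three have the same linear part.
\end{cor}
\begin{proof}
This is the argument of Duistermaat and Heckman \cite{DH82}. On the irreducible locus, $T$ acts freely modulo the centre of $\SU(n)$. Choose a connection form $\Theta$. The form $\omega^\ell_q-2\pi\ip{\Theta\wedge dx_q}$ descends to the quotient by $T$, and its differential is $-2\pi\ip{d\Theta\wedge dx_q}$. By Stokes' theorem, the period has differential $-2\pi\ip{\int_{Z_x}d\Theta,dx_q}$. The integral is a characteristic number, and so is constant.
\end{proof}

\section{Positivity over the Hitchin base}\label{sec:positivity}

To prove Theorem~\ref{thm:B} we need a uniform lower bound for $V_0$. A variational principle reduces this to an estimate on the ends.

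\subsection{A variational lower bound}

We say that a solution has \emph{test sections with constants $(t_0,M,\delta_0)$} if for each $b\in\z$ there is a section $\sigma_b$ on $\{t\geq t_0\}$ such that
\[
\sigma_b\to b\ \text{ as }t\to\infty,\qquad|\nabla\sigma_b|\leq M|b|\,e^{-\delta_0(t-t_0)} .
\]

\begin{lemma}[Dirichlet principle]\label{lem:dirichlet}
In this case $V_0\geq-t_0-M'$, where $M'$ depends only on $M$ and $\delta_0$.
\end{lemma}
\begin{proof}
Let $b\in\w$, and choose $\xi\in\cK$ with $b(\xi)=b$. Let $\eta=(t-t_0)\sigma_b$ for $t\geq t_0$, and let $\eta=0$ elsewhere. Integrating $\nabla_0\sigma_b$ from infinity shows that $\sigma_b-b$ decays exponentially, and that $|\sigma_b|^2=|b|^2(1+O(e^{-\delta_0(t-t_0)}))$ with a constant depending only on $M$ and $\delta_0$. Hence
\[
\ip{\nabla\eta,\nabla\eta}_0\leq2\pi(M'-t_0)|b|^2 .
\]
Integration by parts gives $\ip{\nabla\eta,\nabla\xi}_0=-2\pi t_0|b|^2$, and Lemma~\ref{lem:green} gives $\ip{\nabla\xi,\nabla\xi}_0=2\pi\ip{V_0b,b}$. The difference $\nabla(\eta-\xi)$ has limit zero, so no regularization enters its norm. Therefore
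\[
0\leq\|\nabla(\eta-\xi)\|_{L^2}^2\leq2\pi(M'-t_0)|b|^2+4\pi t_0|b|^2+2\pi\ip{V_0b,b}. \qedhere
\]
\end{proof}

\subsection{Uniform estimates on the ends}

We use the following form of Simpson's main estimate.

\begin{prop}[{\cite{Sim90}; \cite[\S2]{Moc16}}]\label{prop:simpson}
Consider a rank $n$ harmonic bundle on the disc $|w|<r$, with $\theta=f\,dw$.
\begin{enumerate}[(i)]
\item If the eigenvalues of $f$ are bounded by $M$, then $|f|\leq C(1+M)$ on $|w|<r/2$, where $C=C(n,r)$.
\item Let $\mu_1,\dots,\mu_n\in\C$ satisfy $d=\min_{j\neq l}|\mu_j-\mu_l|\geq1$ and $|\mu_j|\leq Nd$. Suppose that the eigenvalues $\lambda_j$ of $f$ satisfy $|\lambda_j-\mu_j|\leq d/100$ on the disc. Then the eigenprojections satisfy $|\pi_j-\pi_j^\dagger|\leq Ce^{-cd}$ on $|w|<r/2$, where $C,c>0$ depend only on $n,r,N$.
\end{enumerate}
\end{prop}

If $|f|\leq M$ with $M\geq1$, then the curvature is $O(M^2)$. After rescaling a disc of radius comparable to $1/M$, the solution is uniformly smooth in a Coulomb gauge. Solutions of $\Delta\eta=0$ or $\cD v=0$ therefore satisfy uniform interior estimates at the scale $1/M$.

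\begin{lemma}[Irregular ends]\label{lem:wild}
Suppose $\partial_wQ_p=e^{kw}(\diag(q_j)+O(e^{-t}))$, with $k\geq1$ and distinct $q_j$. There are $\eta_0,t_1,C,c>0$, depending only on $k$ and the $q_j$, with the following property. If $t_0\geq t_1$ and the eigenvalues of $f$ satisfy $|e^{-kw}\lambda_j-q_j|\leq\eta_0$ for $t\geq t_0-1$, then
\[
|\pi_j-\pi_j^\dagger|+|\nabla\pi_j|\leq C\exp(-ce^{kt})\qquad(t\geq t_0).
\]
Higher covariant derivatives satisfy bounds of the same form. A framed solution then has test sections on this end with constants $(t_0,M,1)$, where $M$ depends only on $k$ and the $q_j$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:simpson} on discs of a fixed small radius centred at $w_0$, with $\mu_j=q_je^{kw_0}$. This bounds $\pi_j-\pi_j^\dagger$, and also gives $|f|\leq Ce^{kt}$.

The operators $\nabla_0+i\nabla_1$ and $\nabla_2+i\nabla_3$ annihilate $\pi_j$, and their conjugates annihilate $\pi_j^\dagger$. By \eqref{eq:hitchin}, both $\pi_j$ and $\pi_j^\dagger$ lie in the kernel of $\Delta$. Also $|\nabla\pi_j|\leq C|\nabla(\pi_j-\pi_j^\dagger)|$. Interior estimates at the scale $e^{-kt}$ now bound the derivatives. They lose only powers of $e^{kt}$, which are absorbed by decreasing $c$.

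In the framing, $f$ differs from its diagonal model by a term tending to zero, so $\pi_j$ tends to the $j$th coordinate projection. For $b=\diag(b_j)$, take $\sigma_b=\frac12\sum_jb_j(\pi_j+\pi_j^\dagger)$.
\end{proof}

At a tame pole the eigenvalues of the residue may coincide, so Proposition~\ref{prop:simpson}(ii) is not available. We use a convexity argument instead.

\begin{lemma}[Tame ends]\label{lem:tame}
Suppose $Q_p=0$. Given $M_0,\delta_0>0$, there are $t_0$ and $M$ with the following property. Every framed solution with $\gap(x)\geq2\delta_0$, and with eigenvalues of $f$ bounded by $M_0$ on the end, has test sections on this end with constants $(t_0,M,\delta_0)$.
\end{lemma}
\begin{proof}
All constants $C$ below depend only on $n$, $M_0$ and $\delta_0$. By Proposition~\ref{prop:simpson}(i), $|f|\leq C$ for $t\geq1$.

\emph{Step 1 (the curvature is uniformly small).} Put $\mathbf F=(0,F_{01},F_{02},F_{03})$. Equations \eqref{eq:hitchin} and the Bianchi identity give $\Delta X_2=\Delta X_3=0$ and $\cD\mathbf F=0$ on the end. It follows that $E(t)=\int(|X_2|^2+|X_3|^2)\,dy$ satisfies
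\[
E''(t)=4\int|\mathbf F|^2\,dy .
\]
So $E$ is convex and bounded on $[1,\infty)$. Hence $E'(\tau)\to0$ and $-E'(\tau)\leq C/(\tau-1)$. This gives $\int_{t\geq\tau}|\mathbf F|^2\leq C/(\tau-1)$, and interior estimates give
\begin{equation}\label{eq:small}
|\mathbf F|\leq Ct^{-1/2}\qquad(t\geq3).
\end{equation}

\emph{Step 2 (a weighted estimate).} Pass to the gauge on the end which has $X_0=0$ and agrees with the framing at $t=\infty$. In this gauge $X=X^\md+u$ and $\partial_tu=\mathbf F$. Both $u$ and $\mathbf F$ decay exponentially, at a rate that may depend on the solution. The equation $\cD\mathbf F=0$ reads
\[
(\partial_t+B)\mathbf F=\mathbf G,\qquad|\mathbf G|\leq C|u||\mathbf F| .
\]
Here $B$ is a self-adjoint operator on the circle with $B^2=-\sum_{\mu\geq1}(\nabla^\md_\mu)^2$. It has no eigenvalue in $(0,2\delta_0)$.

Expand in eigenfunctions of $B$. If $\mathbf F$ decays at rate $\gamma$, then $\mathbf G$ decays at rate $2\gamma$, and so $\mathbf F$ decays at rate $\min(2\gamma,\delta_0)$. Iterating gives $e^{\delta_0t}\mathbf F\in L^2$. The spectrum of $B-\delta_0$ is at distance at least $\delta_0$ from zero. So for every $\tau$, the same expansion gives
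\[
\|e^{\delta_0(t-\tau)}\mathbf F\|_{L^2(t\geq\tau)}\leq C\big(\|\mathbf F(\tau)\|_{L^2(S^1)}+\|e^{\delta_0(t-\tau)}\mathbf G\|_{L^2(t\geq\tau)}\big).
\]
Fix $\eta_0>0$ so small that the last term can be absorbed whenever $|u|\leq\eta_0$ on $\{t\geq\tau\}$.

\emph{Step 3 (a continuity argument).} Let $\tau\geq3$ be the least number such that $|u|\leq\eta_0$ on $\{t\geq\tau\}$. By Step 2, \eqref{eq:small} and interior estimates, $|\mathbf F|\leq C\tau^{-1/2}e^{-\delta_0(t-\tau)}$ for $t\geq\tau$. Integrating from infinity gives
\[
|u|\leq C\tau^{-1/2}e^{-\delta_0(t-\tau)}\qquad(t\geq\tau).
\]
If $\tau>3$, then $\max_y|u(\tau,y)|=\eta_0$, and hence $\tau\leq C^2/\eta_0^2$. So $\tau$ is at most some uniform $t_0$. Take $\sigma_b$ to be the constant section $b$ in this gauge, so that $\nabla\sigma_b=[u,b]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
On $\mathcal P$ the gap is bounded below. At a tame pole, the eigenvalues of $f$ are uniformly bounded over $\mathcal B$, so Lemma~\ref{lem:tame} applies. At an irregular pole, the characteristic polynomial of $e^{-kw}f$ is holomorphic in $z$ on the unit disc and is uniformly bounded over $\mathcal B$. At $z=0$ its roots are the $q_j$. So the hypothesis of Lemma~\ref{lem:wild} holds with a uniform $t_0$. We thus have test sections with uniform constants on all ends, and Lemma~\ref{lem:dirichlet} bounds $V_0$ from below. Now apply Theorem~\ref{thm:A}(ii).
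\end{proof}

\section{The Ooguri-Vafa space}\label{sec:OV}

We specialize to the setting of Theorem~\ref{thm:C}. Now $z=e^{w}$ is the affine coordinate on $\mathbb{CP}^1\setminus\{\infty\}$, and the model is $f=(z^2+m)H$. We write elements of $\z$ as real multiples of $iH$, noting that $|iH|^2=2$. For a framed solution, $\det(\theta/dz)$ is entire and equals $-(z^2+2m)+o(1)$, so it equals $-(z^2+2m)$.

\subsection{The underlying manifold}

We take one result from Tulli \cite[\S\S3--4]{Tul25}. For each $m\in\C$ and each value of the parabolic weight in $\R/\Z$, there is exactly one isomorphism class of $\SU(2)$ harmonic bundles on $\C$ with that weight and with $\det\theta=-(z^2+2m)dz^2$.

\begin{lemma}[Fibres of the moment map]\label{lem:fibres}
The map $x:\X\to\R/\Z\times\C$ is surjective, and its fibres are the $T$-orbits.
\end{lemma}
\begin{proof}
Take a harmonic bundle as above. Near infinity, split it into the eigenline with $\lambda\sim z^2$ and its orthogonal complement. By Lemma~\ref{lem:wild}, the off-diagonal parts of $A$ and $f$ are $O(\exp(-ce^{2t}))$ with all derivatives, and so is the curvature of the eigenline. Trivialize the eigenline in a temporal gauge whose limiting connection form is constant. Since $\lambda=z^2+m+O(e^{-2t})$, the resulting frame puts the solution in $\cC_\delta$ for any $\delta<1$.

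The eigenline has a holomorphic section of size $|z|^{x_1}$, so $x_1$ is the parabolic weight up to sign. For any framing, $x_1\in\R/\Z$ is determined by the limiting holonomy on this eigenline. By Lemma~\ref{lem:gauge}, two framings of the same harmonic bundle differ by $\Gamma$ and $T$. The claim now follows from Tulli's result.
\end{proof}

A reducible solution is a sum of two flat line bundles on $\C$, so it has $m=0$ and $x_1\in\Z$. Thus the only reducible point is the solution $p_0$ with $A=0$ and $\theta=zH\,dz$. Away from $p_0$, the map $x$ is a principal bundle for the circle $T/\{\pm1\}$, and $\X$ has dimension $4$.

At $p_0$ we have $\w=0$. Hence $T_{p_0}\X=\cH_0$, and $g_\ell$ is positive definite near $p_0$. Direct substitution shows that
\[
\dot\theta=e^{-2|z|^2}E_{12}\,dz,\qquad\dot A^{0,1}=-e^{-2|z|^2}E_{12}\,d\bar z
\]
lies in $\cH_0$, where $E_{12}$ is the elementary matrix. So $p_0$ is not isolated, and $\X$ is a connected $4$-manifold. The generator $Y$ of $iH\in\z$ acts on $T_{p_0}\X\cong\HH$ with weight $2$. In particular $\X/T$ is a topological $3$-manifold. By invariance of domain, $x$ maps it homeomorphically onto $\R/\Z\times\C$.

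\subsection{Computing the Robin operator}

Away from $p_0$, the operator $V_\ell$ is a real function of $x$.

\begin{lemma}[Gibbons-Hawking form]\label{lem:GH}
There is a connection form $\Theta$ with $\Theta(Y)=1$ such that
\begin{equation}\label{eq:GH}
g_\ell=4\pi\big(V_\ell\,|dx|^2+V_\ell^{-1}\Theta^2\big),\qquad\omega_I^\ell=4\pi(\Theta\wedge dx_1+V_\ell\,dx_2\wedge dx_3),
\end{equation}
and cyclically. The function $V_0$ is harmonic away from $x=0$, and $V_0-\frac1{4|x|}$ extends harmonically across $x=0$.
\end{lemma}
\begin{proof}
Work locally, with $\ell$ so large that $V_\ell>0$. Let $\xi\in\cK$ have $b(\xi)=iH$. The vector $\nabla\xi$ represents $V_\ell Y$, and its squared length is $4\pi V_\ell$. The vectors $I\nabla\xi,J\nabla\xi,K\nabla\xi$ lift the coordinate vector fields. They do not depend on $\ell$, and we let $\Theta$ annihilate them. This gives \eqref{eq:GH}. Since $|Y|^2=4\pi/V_\ell$, the function $V_0$ is smooth. Closedness of the forms gives $d\Theta=-{\star}dV_0$, so $V_0$ is harmonic.

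Let $r$ be the distance from $p_0$. Since $Y$ has weight $2$, we have $|Y|\sim2r$. Its moment map $4\pi x$ satisfies $4\pi|x|\sim r^2$. Hence $V_\ell\sim\pi/r^2\sim1/(4|x|)$. A harmonic function which is $o(1/|x|)$ has a removable singularity.
\end{proof}

The average of $V_0$ over the weight can be read off from holomorphic data.

\begin{lemma}[The zero mode]\label{lem:zero}
For $m\neq0$, the average $\overline V=\int_0^1V_0\,dx_1$ equals $-\frac12\log\frac{|m|}2$.
\end{lemma}
\begin{proof}
Fix $m$, and lift the loop $x_1=s\in[0,1]$ horizontally for $\Theta$. Represent the lift by a smooth path $X_s$ in some $\cC_\delta$. Then
\[
\partial_sX_s=I\nabla\xi_s+\nabla\eta_s,\qquad\xi_s=(t+V_0(s))\,iH+O(e^{-\eps t}),\qquad\eta_s\in W^3_\eps .
\]
Both $\xi_s$ and $\eta_s$ depend continuously on $s$. Indeed, $\Delta$ is invertible on $\{\xi\in\cE:b=0\}$ by Lemma~\ref{lem:lagrangian}(iii), and $\nabla$ is injective with closed image on $W^3_\eps$.

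The displayed equation says that $(\bar\partial_A,\theta)$ moves by the infinitesimal complex gauge transformation
\[
\psi_s=\eta_s+i\xi_s=-(t+V_0(s))H+O(e^{-\eps t}).
\]
Solve $\partial_sG_s=G_s\psi_s$ with $G_0=1$. Then $G_1$ is an isomorphism of Higgs bundles over $\C$ from $X_1$ to $X_0$, and $\det G_1=1$. By Duhamel's formula, its operator norm is $e^{t+\overline V}(1+o(1))$.

By Lemma~\ref{lem:fibres}, $X_1$ is also unitarily isomorphic to $X_0$. We obtain an automorphism $U$ of the Higgs bundle $X_0$ with
\[
\det U=1,\qquad\|U\|\sim e^{\overline V}|z|\quad(z\to\infty).
\]
Since $m\neq0$, the endomorphism $\theta/dz$ is nowhere scalar. So $U=\alpha+\beta\,\theta/dz$ for entire functions $\alpha$ and $\beta$. The eigenlines are asymptotically orthogonal, so $\|U\|\sim\max|\alpha\pm\beta\sqrt{z^2+2m}|$. It follows that $\alpha$ is a polynomial of degree at most one and $\beta$ is a constant. The equation $\alpha^2-\beta^2(z^2+2m)=1$ and the growth of $U$ force $\alpha=\pm\beta z$ and $\beta^2=-1/(2m)$. Therefore $e^{\overline V}=2|\beta|=(|m|/2)^{-1/2}$.
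\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The Ooguri-Vafa potential $V^\ov$ is the regularized periodic sum of $1/(4\pi|x|)$. By Poisson summation \cite{GW00,Tul25},
\[
V^\ov=-\frac1{2\pi}\log\frac{2|m|}{|\Lambda|}+\frac1{\pi}\sum_{N\geq1}\cos(2\pi Nx_1)K_0(4\pi N|m|).
\]
Take $|\Lambda|=4e^{2\ell}$. By Lemma~\ref{lem:GH}, the difference $V_\ell-\pi V^\ov$ extends to a harmonic function on $\R^3$, periodic in $x_1$.

The eigenvalues of $f$ are $\pm z^2(1+2m/z^2)^{1/2}$. So Lemma~\ref{lem:wild} applies with $t_0=\frac12\log(1+|m|)+C$, and Lemma~\ref{lem:dirichlet} gives
\[
V_0\geq-\tfrac12\log(1+|m|)-C' .
\]
Hence $V_\ell-\pi V^\ov$ is bounded below, and so it is constant by Liouville's theorem. By Lemma~\ref{lem:zero} its average over $x_1$ is zero. This proves \eqref{eq:OVV}.

The form $\Theta/\pi$ has period $1$ on the fibres, and \eqref{eq:GH} becomes
\[
g_\ell=4\pi^2\big(V^\ov|dx|^2+(V^\ov)^{-1}(\Theta/\pi)^2\big).
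\]
This is the Gibbons-Hawking metric that defines $\mathcal M^\ov(\Lambda)$, and the three K\"ahler forms match in the same way. A circle bundle with connection is determined by its curvature up to a flat bundle. The flat bundle is determined by its holonomy around the $x_1$-circle, and this is the freedom recorded by $\arg\Lambda$ \cite[\S2.2]{Tul25}. The resulting isometry extends over $p_0$ by continuity.
\end{proof}

\begin{remark}[The cutoff]
The large eigenvalue of $U$ is asymptotic to $\pm2\beta z$, and $(2\beta)^2=-2/m=4i/(x_2+ix_3)$. This is consistent with the value $\Lambda=4i$ that Tulli obtained from Stokes data, which corresponds to $\ell=0$.
\end{remark}

\subsection{The magnetic angles}

Let $m\neq0$, let $h$ be the harmonic metric, and let $h_{\mathrm{sf}}$ be the semiflat metric of \cite{Nac24}. The eigenlines of $\theta$ form a line bundle on the spectral curve $\Sigma=\{\tau^2=z^2+2m\}$. The metric $h_{\mathrm{sf}}$ makes the eigenlines orthogonal and flat, and has the same growth rates as $h$ at infinity. At a ramification point, a local generator of the eigenline has squared $h_{\mathrm{sf}}$-norm comparable to $|\tau|$.

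The angles $\theta_m$ and $\theta_m^{\mathrm{shift}}$ are given by one and the same formula, applied to $h$ and to $h_{\mathrm{sf}}$. The metric enters only through the integral along a path of the $(1,1)$ entry of its Chern connection in a fixed eigenframe.

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $D_h$ be the Chern connection and $\pi$ the eigenprojection. The $(1,1)$ entry is the connection form of $\pi\circ D_h$ on the eigenline. We show that this connection equals the Chern connection of $h_{\mathrm{sf}}$.

Its $(0,1)$-part is $\bar\partial$, and its curvature is $\tr(\pi F_{D_h})+\tr(\pi D_h\pi\wedge D_h\pi)$. The first term is $-\tr(\pi[\theta,\theta^\dagger])=0$. The second vanishes because $D_h\pi$ has type $(1,0)$. So the difference of the two connections is a holomorphic $1$-form away from the ramification points. Mochizuki \cite{Moc24} observed that such a form extends across them, and we recall why.

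Near a ramification point, choose a holomorphic frame in which $\theta=\left(\begin{smallmatrix}0&1\\ \tau^2&0\end{smallmatrix}\right)dz$. The eigenline is generated by $(1,\tau)$, with dual covector $\frac12(1,\tau^{-1})$. In this frame $D_h=d+O(1)\,dz$, and $dz=O(\tau)\,d\tau$. So the connection form is $\frac{d\tau}{2\tau}+O(1)\,d\tau$, just as it is for $h_{\mathrm{sf}}$.

At the two punctures of $\Sigma$, Lemma~\ref{lem:wild} and the equality of growth rates show that the difference is $o(dz/z)$. It therefore extends to a holomorphic $1$-form on the compactification of $\Sigma$. This curve has genus zero, so the form vanishes.
\end{proof}

Together with \cite[Theorem B]{Nac24}, this identifies the regularized semiflat Atiyah-Bott form with $-4\pi^2$ times the semiflat Ooguri-Vafa form, off the Hitchin section as well as on it.

\appendix

\section{Weighted estimates}\label{sec:appendix}

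Call a weight $\gamma$ \emph{admissible} if $0<|\gamma|<\gap(x)$.

\begin{lemma}[Model operators]\label{lem:model}
Let $P$ be one of $\nabla^\md$, $\cD^\md$, $\Delta^\md$, acting on $\mathfrak{gl}_n$-valued sections on an end. Let $o$ be its order, and let $k\geq o$.
\begin{enumerate}[(a)]
\item For admissible $\gamma$ there are $R$ and $C$ such that, for all $\eta\in W^k_\gamma$,
\[
\|\eta\|_{W^k_\gamma(t\geq1)}\leq C\big(\|P\eta\|_{W^{k-o}_\gamma}+\|\eta\|_{L^2(t\leq R)}\big).
\]
\item Let $\gamma\leq\gamma'$ be admissible, and suppose $\eta\in W^0_\gamma$ and $P\eta\in W^{k-o}_{\gamma'}$. If $\gamma$ and $\gamma'$ have the same sign, then $\eta\in W^k_{\gamma'}$ on $\{t\geq1\}$. Otherwise this holds after subtracting a block diagonal term. That term is a constant if $o=1$, and has the form $bt+c$ if $o=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operators preserve each block. If $\kappa_{jl}=0$, they have constant coefficients on the $(j,l)$ block. They are elliptic, except for $\nabla^\md$, which up to sign is the restriction of the elliptic operator $(\cD^\md)^*$ to the first component. Their indicial roots are
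\[
\pm\,|x^{jl}+(N,0,0)|,\qquad N\in\Z .
\]
The only root of modulus less than $\gap(x)$ is $0$, which occurs for $j=l$ and $N=0$. Both claims then follow by expanding in Fourier series in $y$; see \cite{LM85}.

Suppose $\kappa_{jl}>0$. On this block, $|\ad X^\md_2|^2+|\ad X^\md_3|^2$ is comparable to $\rho^2$ for large $t$, and all derivatives of the coefficients are $O(\rho)$. For $\eta$ compactly supported in $\{t\geq R\}$, with $R$ large,
\[
\int\ip{\Delta^\md\eta,\eta}\geq c\big(\|\partial\eta\|^2+\|\rho\eta\|^2\big).
\]
For the first order operators, $P^*P=\Delta^\md+O(\rho)$. Conjugating by $e^{\psi(t)}$, where $\psi$ has bounded derivatives, adds terms of lower order. All these errors are absorbed for large $R$, because $\rho\to\infty$. Since $\log\rho$ is itself such a function $\psi$, we obtain $\|e^\psi\eta\|_{W^o_0}\leq C\|e^\psi P\eta\|_{L^2}$. (For $\Delta^\md$, the second derivatives are controlled by the estimate for the flat Laplacian.) Differentiating the equation gives the estimates for higher $k$, and cutting off gives (a).

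For (b), use weights which equal the desired one for $t\leq R'$ and then decrease with a fixed large negative slope. The constants do not depend on $R'$, so we may let $R'\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fredholm}]
Write $X=X^\md+u$ on the ends. The difference $\Delta-\Delta^\md$ consists of terms of the form $[\nabla^\md u,\eta]$, $[u,\nabla^\md\eta]$ and $[u,[u,\eta]]$. By \eqref{eq:mult} it maps $W^{k+1}_\gamma$ to $W^k_{\gamma+\delta}$ for $k=0,1$. As a map $W^{k+2}_\gamma\to W^k_\gamma$ it is compact, as one sees by approximating $u$ by smooth compactly supported sections. The same applies to the first order operators. So the estimate of Lemma~\ref{lem:model}(a) holds for $\Delta$, $\nabla$ and $\cD$ up to a compact term. These operators thus have finite-dimensional kernel and closed image at admissible weights.

Let $\xi\in W^0_{-\delta}$ satisfy $\Delta\xi=0$. Caccioppoli's inequality gives $\xi\in W^1_{-\delta}$, so $\Delta^\md\xi\in W^0_0$. Lemma~\ref{lem:model}(b) gives $\xi\in W^2_{-\gamma}$ for every small $\gamma>0$. Then $\Delta^\md\xi\in W^1_{\delta-\gamma}$, and a second application gives $\xi\in\cE$. In particular $\cN$ is finite-dimensional, and it is also the kernel of $\Delta$ in $W^0_{-\gamma}$ for every $0<\gamma\leq\delta$.

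By duality, the image of $\Delta:W^2_\gamma\to W^0_\gamma$ is the annihilator of $\cN$. If $\xi\in W^2_\gamma$ and $\Delta\xi\in W^1_\gamma$, then $\Delta^\md\xi\in W^1_\gamma$, and so $\xi\in W^3_\gamma$. Finally, a harmonic section in $W^3_\gamma$ is parallel and decays, so it vanishes.
\end{proof}

\end{document}
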